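\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\Vb}{\overline{V}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\gm}{g_{\mathrm{mod}}}
\newcommand{\go}{g_{\mathrm{OV}}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Nil}{Nil}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title[Einstein Dehn filling of complex-hyperbolic surfaces]{Einstein Dehn filling of complex-hyperbolic surfaces}
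\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that complex-hyperbolic Einstein Dehn filling can be performed in dimension four, provided the cusps are filled with orientation-reversed neighborhoods of Kodaira fibers. As an application, we obtain an Einstein manifold homeomorphic to $\CP^2\#\CP^2\#\CP^2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the main result}

The toral cusps of a finite-volume real-hyperbolic manifold can be closed up along long slopes so as to produce closed Einstein manifolds, which converge to the original manifold as the slopes get longer. This is Anderson's extension~\cite{And06} of Thurston's Dehn filling theorem; see also Bamler~\cite{Bam12}. The corresponding problem for complex-hyperbolic surfaces is raised in~\cite{And10}. Di Cerbo and Golla~\cite{DG} examined the natural candidate, in which each cusp is filled with a disk bundle over a torus. They proved that this filling involves no choice of slope, and that it may carry no Einstein metric. We show that the problem has a positive answer with a different filling.

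The cross-section of a torus-like cusp is a circle bundle over a torus, with Euler number $e>0$. A \emph{slope} is a primitive class in the first homology of the base torus. We measure its length in a fixed flat metric. Let $N_e$ be a regular neighborhood of a Kodaira fiber of type $I_e$, with the orientation opposite to the complex one. It has a circle action with $e$ fixed points, whose orbit space is a solid torus. We can therefore attach $N_e$ to the truncated cusp in such a way that the meridian goes to any given slope. Given a slope $\sigma_i$ for each cusp of a surface $X$, we call $M_\sigma$ the resulting closed $4$-manifold.

\begin{theorem}\label{main}
Let $(X,g_X)$ be a non-compact complex-hyperbolic surface of finite volume, whose cusps are all torus-like, normalized by $\Ric=-6g_X$. For each $C\ge1$ there is an $\ell_0$ with the following property. If all the slopes $\sigma_i$ have length in $[\ell,C\ell]$ for some $\ell\ge\ell_0$, then $M_\sigma$ admits a strictly stable Einstein metric $g_\sigma$ with $\Ric=-6g_\sigma$. As $\ell\to\infty$, the metrics $g_\sigma$ converge to $g_X$ smoothly on compact subsets of $X$, and $\Vol(M_\sigma,g_\sigma)\to\Vol(X,g_X)$.
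\end{theorem}

Thus every such surface is a limit of closed Einstein $4$-manifolds of fixed Euler characteristic and signature. There is no restriction on the Euler numbers and no passage to a finite cover. In particular, the theorem applies to all the surfaces of~\cite{DG}. The simplest of them, due to Hirzebruch~\cite{Hir84}, gives the following result.

\begin{theorem}\label{definite}
For each integer $d\ge1$ there is a closed negative Einstein $4$-manifold with fundamental group $\IZ/d$ and with positive definite intersection form of rank three. In particular, there is an Einstein manifold homeomorphic to $\CP^2\#\CP^2\#\CP^2$.
\end{theorem}

Three is the largest possible rank: by the Hitchin--Thorpe inequality and its equality case~\cite{Hit74}, no Einstein manifold is homeomorphic to $\#k\,\CP^2$ for $k\ge4$. As far as we know, the only simply connected Einstein $4$-manifolds with definite intersection form known until now were $S^4$ and $\CP^2$. The recent toric constructions of Ozuch~\cite{Ozu26} and of Li and Sun~\cite{LS26} cannot give others, because simply connected toric Einstein $4$-manifolds satisfy $\chi\ge3|\tau|$ by~\cite{LS26}.

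Theorem~\ref{main} is proved by gluing. The role of Anderson's black hole metric is played by an Einstein metric with Heisenberg symmetry, which we find by a shooting argument. It is asymptotically complex-hyperbolic at one end. At the other end it has a singularity, which we resolve with the Ooguri--Vafa metric~\cite{OV96}, in the spirit of Gross and Wilson~\cite{GW00}. The hyperk\"ahler orientation of this last piece is opposite to the complex orientation of $X$. With this orientation the self-dual block of the curvature operator is negative definite outside a very small core, and this is what controls the linearized equation.

\subsection*{Organization}
Section~\ref{s:background} describes the fillings and discusses earlier work. Section~\ref{s:formulas} collects the formulas that we use. In Section~\ref{s:models} we construct and study the two local models. Theorem~\ref{main} is proved in Section~\ref{s:gluing}, and Theorem~\ref{definite} in Section~\ref{s:definite}.

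\section{Background and motivation}\label{s:background}

The Heisenberg group $\Nil$ acts simply transitively on $\IR^3$ by
\[
(x,y,z)\mapsto(x+x_0,\ y+y_0,\ z-x_0y+z_0),
\]
preserving $dx$, $dy$, and $\theta=dz+x\,dy$. For any $a_0,b_0>0$, the metric
\begin{equation}\label{cusp}
g_\infty=dt^2+\ee^{2t}(a_0^2\,dx^2+b_0^2\,dy^2)+4a_0^2b_0^2\,\ee^{4t}\theta^2
\end{equation}
on $\IR\times\Nil$ is the complex-hyperbolic metric with $\Ric=-6g_\infty$. A torus-like cusp is a quotient of $\{t\le T_*\}$ by a lattice $\Gamma\subset\Nil$. Every orientation-preserving similarity of the plane $(\IR^2,a_0^2dx^2+b_0^2dy^2)$ lifts to an isometry of $g_\infty$.

Filling all the cusps of $X$ with disk bundles gives the toroidal compactification $\overline X$. The gluing that defines $M_\sigma$ is written in coordinates in Section~\ref{s:OV}. The two manifolds are related as follows.

\begin{proposition}\label{p:topology}
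If the cusps of $X$ have Euler numbers $e_i$, then
\[
\chi(M_\sigma)=\chi(\overline X)+\sum e_i,\qquad \tau(M_\sigma)=\tau(\overline X)+\sum e_i .
\]
Moreover, $\pi_1(M_\sigma)$ is the quotient of $\pi_1(\overline X)$ by the normal closure of the slopes, viewed as loops on the compactifying tori.
\end{proposition}

\begin{proof}
The disk bundle has $\chi=0$ and $\tau=-1$. The manifold $N_e$ retracts onto a cycle of $e$ spheres and has $\chi=e$ and $\tau=e-1$. The two formulas follow by additivity. In both cases the fundamental group of the boundary surjects onto that of the filling. The kernel is generated by the fiber for the disk bundle, and by the fiber and a lift of the slope for $N_e$. Now apply van Kampen's theorem.
\end{proof}

The earlier constructions that close complex-hyperbolic cusps are K\"ahler. Biquard and Guenancia~\cite{BG22} approximate a ball quotient by K\"ahler--Einstein metrics on $\overline X$ with small cone angles along the compactifying tori. Fu, Hein, and Jiang~\cite{FHJ} describe a degeneration of smooth K\"ahler--Einstein surfaces in which a Tian--Yau space bubbles off and an asymptotically complex-hyperbolic cusp forms. Their limit is not a ball quotient. Lee, Li, and Liu~\cite{LLL26} obtain an analogue of Dehn filling for complete K\"ahler--Einstein surfaces, with singular fillings. In Theorem~\ref{main} the limit is any prescribed ball quotient with torus-like cusps, and the approximating metrics are smooth.

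\section{Einstein metrics on $4$-manifolds and Weitzenb\"ock formulas}\label{s:formulas}

Our general reference is~\cite{Bes87}. We write $\Delta=-\nabla^*\nabla$, and $\|\cdot\|$ is the $L^2$-norm. Put
\[
E(g)=\Ric_g+6g,\qquad B_gh=-\dv h+\tfrac12d\tr h,\qquad L_g=\Delta_L+12,
\]
where $\Delta_L=\nabla^*\nabla+\cdots$ is the Lichnerowicz Laplacian. If $\dv^*$ denotes the symmetrized covariant derivative, then
\begin{equation}\label{bianchi}
DE_g(h)=\tfrac12L_gh-\dv^*B_gh,\quad B_gE(g)=0,\quad B_g\dv^*b=\tfrac12(\nabla^*\nabla b-\Ric b).
\end{equation}
The operator $L_g$ preserves trace-free tensors, and acts as $\nabla^*\nabla+12$ on multiples of $g$. An Einstein metric with $L_g>0$ is strictly stable.

Let $R_+=W^++\mathrm{scal}/12$ be the block of the curvature operator acting on $\Lambda^+$. A trace-free symmetric tensor is a section of $\Lambda^+\otimes\Lambda^-$, that is, an anti-self-dual $2$-form with values in $\Lambda^+$. Up to terms bounded by $|E(g)|$, the twisted Hodge Laplacian on such forms is $\nabla^*\nabla-2W^-+\mathrm{scal}/3$, while $L_g=\nabla^*\nabla-2W^--2W^++\mathrm{scal}/6$. Hence, for trace-free $h$ of compact support,
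\begin{align}
\langle L_gh,h\rangle&=2\|d^\nabla h\|^2-2\langle R_+h,h\rangle+O\Big(\int|E(g)||h|^2\Big),\label{weitz}\\
\|\nabla h\|^2&=2\|d^\nabla h\|^2+O\Big(\int|\Rm||h|^2\Big).\label{weitz2}
\end{align}
That $R_+<0$ implies rigidity is a theorem of Fine, Krasnov, and Singer~\cite{FKS21}. For stability, and for formulas of the type~\eqref{weitz}, see~\cite{BO,Art26}.

Finally, if $E(g)=0$, then Hamilton's equation~\cite{Ham86} reads
\begin{equation}\label{hamilton}
\Delta R_+=-12R_+-2R_+^2-4R_+^\#,
\end{equation}
where $R_+^\#$ is the cofactor matrix. For a general metric there are additional terms of the form $\nabla^2E(g)$ and $\Rm*E(g)$.

\section{The local models}\label{s:models}

In Sections~\ref{s:models} and~\ref{s:gluing} we use the orientation \emph{opposite} to the complex one, so that $R_+=-2\,\mathrm{Id}$ for $g_X$.

\subsection{A singular Einstein metric with Heisenberg symmetry}

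\begin{proposition}\label{p:model}
There is a metric $\gm=dt^2+a(t)^2dx^2+b(t)^2dy^2+c(t)^2\theta^2$ on $(0,\infty)\times\Nil$, with $E(\gm)=0$, that has the following properties.
\begin{enumerate}
\item $R_+$ is negative definite, and $n:=c/(2ab)>1$.
\item As $t\to\infty$, $\gm-g_\infty=O(\ee^{-4t})$ with all derivatives, for some $a_0,b_0$.
\item There are a constant $k$ and an increasing function $r(t)$, with $r(0)=0$, such that
\[
\gm=W\big(F^4dr^2+F^2(r^2dy^2+dx^2)\big)+W^{-1}\theta^2 .
\]
Put $\Vb=k-\log r$. As $r\to0$, the functions $F-1$ and $W/\Vb-1$ are $O(r^2\Vb)$, as are all their derivatives in $\log r$. Two eigenvalues of $R_+$ are $-3+O(r^2\Vb)$, the third is $-9r^2(\Vb+1)(1+O(r^2\Vb))$, and $|\nabla R_+|=O(r\Vb)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\alpha,\beta,\gamma$ be the logarithmic $t$-derivatives of $a,b,c$, and let $H$ be their sum. The Einstein equations are
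\begin{gather*}
\alpha'+H\alpha=\beta'+H\beta=6-2n^2,\qquad\gamma'+H\gamma=6+2n^2,\\
\alpha\beta+\beta\gamma+\gamma\alpha=6-n^2 .
\end{gather*}
In particular, $\nu:=(\log n)'=\gamma-\alpha-\beta$ satisfies
\begin{equation}\label{nu}
\nu'+H\nu=6(n^2-1).
\end{equation}
In the coframe $(\vartheta^0,\dots,\vartheta^3)=(dt,a\,dx,b\,dy,c\,\theta)$, the bundle $\Lambda^+$ is spanned by the forms $\vartheta^0\wedge\vartheta^i-\vartheta^j\wedge\vartheta^l$, with $(i,j,l)$ cyclic. Its connection forms are, up to sign, $u_i\vartheta^i$, and $-R_+$ is diagonal with entries $m_i$, where
\begin{gather*}
u_1=\alpha+n,\qquad u_2=\beta+n,\qquad u_3=\gamma-n,\\
m_1=u_2u_3,\qquad m_2=u_1u_3,\qquad m_3=u_1u_2-2nu_3 .
\end{gather*}
The Einstein equations give $m_1+m_2+m_3=6$ and
\begin{gather}
u_i'=m_i-(u_i-n)u_i\quad(i=1,2),\qquad u_3'=m_3-(u_3+n)u_3,\label{ueq}\\
m_i'=u_l(m_j-m_i)+u_j(m_l-m_i).\label{meq}
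\end{gather}

\emph{Solutions near $t=0$.} Let $r=\ee^s$ and $\Omega=r^2F^4W$, and consider the system
\begin{equation}\label{system}
(\log F)_s=Y,\qquad Y_s=12\Omega,\qquad Z_s=6\Omega-Z/W,\qquad W_s=-1-2WZ .
\end{equation}
Set $a=F\sqrt W$, $b=rF\sqrt W$, $c=1/\sqrt W$, and $dt=abc\,ds=\sqrt\Omega\,ds$. Then~\eqref{system} implies the three second-order Einstein equations. The remaining equation is the vanishing of $Y^2+Y-Z^2-Z/W-6\Omega$, and this quantity is a first integral of~\eqref{system}.

Fix any $k\in\IR$, and integrate~\eqref{system} from $s=-\infty$, with $\log F$, $Y$, $Z$, and $W-\Vb$ tending to zero. Consider the half-line where $\Vb\ge2$ and $r^2\Vb\le\epsilon_0$, for a small $\epsilon_0$ independent of $k$. If we solve the first and last equations for $F$ and $W$, the other two become a contraction for $(Y,Z)$ in the sup norm weighted by $r^2\Vb$. Indeed, the term $Z/W$ contributes about $1/(2\Vb)\le1/4$ to the Lipschitz constant, and the other terms contribute $O(\epsilon_0)$. We obtain a solution that depends continuously on $k$, for which $\log F$, $Y$, $Z$, and $W/\Vb-1$ are $O(r^2\Vb)$ uniformly in $k$. The first integral vanishes, so the metric is Einstein. Integrating $Y_s$ and $(Z/\Vb)_s$ gives
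\[
Y=(6r^2\Vb+3r^2)(1+O(r^2\Vb)),\qquad Z=3r^2\Vb\,(1+O(r^2\Vb)).
\]
Since $\sqrt\Omega\,(u_1,u_2,u_3)=(Y-Z,\,1+Y-Z,\,Z)$, this proves (3). For the last estimate in (3), note that $\nabla R_+$ is bounded by the products $u_l(m_i-m_j)$.

The $u_i$ and the $m_i$ are positive for small $t$. As long as the $u_i$ are positive, $\min m_i$ is non-decreasing by~\eqref{meq}. As long as $m_1$ and $m_2$ are positive, no $u_i$ can vanish. So all six functions are positive on the maximal interval of existence.

\emph{The choice of $k$.} We have
\[
n=\frac1{2rF^2W^{3/2}},\qquad(\log n)_s=-1-2Y+3Z+\frac3{2W},
\]
so $n>1$ and $\nu<0$ for small $t$. Let $\mathcal A$ be the set of $k$ for which $n$ takes a value less than $1$, with $\nu<0$ up to that time. Let $\mathcal B$ be the set of $k$ for which $\nu$ takes a positive value, with $n>1$ up to that time. These sets are open and disjoint.

If $k\gg0$, the estimates above hold for $r\le1/k$. They show that $\nu<0$ there, and that $n=O(k^{-1/2})$ at $r=1/k$. Thus $k\in\mathcal A$. If $k\to-\infty$, write~\eqref{system} in the variable $s-k$. Then $\Omega$ carries a factor $\ee^{2k}$, and on $\{\Vb\ge1\}$ the solution converges to $F=1$, $Y=Z=0$, $W=\Vb$. Hence $n>1$ on this set, and $(\log n)_s\to1/2$ at $\Vb=1$. Thus $k\in\mathcal B$ for $k\ll0$.

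Since $\IR$ is connected, we can choose $k\notin\mathcal A\cup\mathcal B$. Then $n>1$ and $\nu<0$ at all times. Otherwise, consider the first time at which this fails. If $n=1$ and $\nu<0$, then $k\in\mathcal A$. If $n>1$ and $\nu=0$, then $k\in\mathcal B$ by~\eqref{nu}. If $n=1$ and $\nu=0$, then $n\equiv1$ by uniqueness for~\eqref{nu}, which is absurd.

\emph{The behavior at infinity.} Away from $t=0$, the function $n$ is bounded and the $m_i$ lie in a compact subset of $(0,6]$. By~\eqref{ueq} the $u_i$ stay in a compact subset of $(0,\infty)$, so the solution exists for all $t$. By~\eqref{meq}, the derivative of $\sum(m_i-2)^2$ is $-2\sum u_l(m_i-m_j)^2$, so $m_i\to2$. Since $n$ is monotone it converges, and then so do the $u_i$, by~\eqref{ueq}. Therefore $\nu\to0$, and~\eqref{nu} forces $n\to1$. Now~\eqref{ueq} gives $(\alpha,\beta,\gamma)\to(1,1,2)$.

Near this limit, the last Einstein equation expresses $H$ as a smooth function of $(\alpha-\beta,\log n,\nu)$. These three variables solve an autonomous system whose linearization has eigenvalues $-4$, $-6$, and $2$. Our solution lies on the stable manifold, which proves (2).
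\end{proof}

\subsection{The Ooguri--Vafa metric}\label{s:OV}

Fix a cusp with Euler number $e$, and a slope of length comparable to $\ell$. After an isometry of~\eqref{cusp}, we may assume that the slope is the vector $(0,2\pi)$ of the $(x,y)$-plane. The image of $\Gamma$ in the plane is then generated by the slope and a vector $(e\delta,y_0)$, where
\[
\delta\asymp\ell^{-2},\qquad T_*=\tfrac12|\log\delta|+O(1).
\]
The center of $\Gamma$ is generated by $z\mapsto z+2\pi\delta$. After conjugating by a translation in $x$, we may also assume that $\Gamma$ contains the lift $(x,y,z)\mapsto(x,y+2\pi,z+\pi\delta)$ of the slope. Let $\Gamma_0\cong\IZ^2$ be generated by these two elements.

Let $K_0,K_1$ be the modified Bessel functions, let $\xi_m=2\pi m/\delta$, and set
\[
V=\Vb+2\sum_{m\ge1}K_0(\xi_mr)\cos\xi_mx,\qquad
\Theta=\theta+2\sum_{m\ge1}rK_1(\xi_mr)\sin(\xi_mx)\,dy .
\]
We regard $(x,r\ee^{iy})=(x_1,x_2+ix_3)$ as coordinates on flat $\IR^3$. Then $V$ is harmonic, with poles at the points $x\in\delta\IZ$ of the axis, and $d\Theta=*dV$. If $\lambda$ is the distance to the set of poles, then $V\sim\delta/(2\lambda)$ at each pole. Fix $r_0$ so small that $V\ge1$ and $t\le1/2$ for $r\le r_0$. The Ooguri--Vafa metric is the Gibbons--Hawking metric
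\[
\go=V(dr^2+r^2dy^2+dx^2)+V^{-1}\Theta^2\qquad(r\le r_0).
\]
Over the segment $j\delta<x<(j+1)\delta$ of the axis, $\Theta$ tends to $dz+(j+\frac12)\delta\,dy$. By our choice of $\Gamma_0$, the holonomy around the axis tends to the identity. So the completion of $(0,r_0]\times\Gamma_0\backslash\Nil$ is a smooth Gibbons--Hawking space $\widetilde N$, with a chain of $(-2)$-spheres over the axis. Its quotient $N$ by $\Gamma/\Gamma_0\cong\IZ$ is a neighborhood of an $I_e$ fiber; see~\cite{GW00}. We form $M_\sigma$ by removing $\{t\le0\}$ from each cusp and completing $\{0<r\le r_0\}$ to $N$.

The bundle $\Lambda^+$ of $\widetilde N$ has the parallel frame $\omega_i=dx_i\wedge\Theta+V*dx_i$. Let $G$ be the group generated by $\iota(x,y,z)=(-x,-y,z)$ and by the elements of $\Nil$ with $x_0\in\delta\IZ$. It preserves $\go$ and $\gm$. A tensor on the filled cusp is \emph{$G$-invariant} if its lift is. Averaging over the $z$-circle, and then over the compact quotient of $G$ by $\Gamma$ and the center of $\Nil$, gives a projection $\Pi$ onto $G$-invariant tensors. For a $G$-invariant metric, $\Pi$ is $L^2$-orthogonal and commutes with all natural linear operators.

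From now on $\delta\to0$, and we ignore logarithmic factors. We write $A\lesssim A'$, or $A=\Ot(A')$, if $|A|\le C_\epsilon\delta^{-\epsilon}A'$ for every $\epsilon>0$. We write $O(\delta^\infty)$ for a quantity that is smaller than every power of $\delta$. Put
\[
\rho=(r^2+\delta^2)^{1/2},\qquad r_1=\delta|\log\delta|^2 .
\]
Then $V\lesssim\rho/\lambda$. For $r\ge r_1$, both $V-\Vb$ and $\Theta-\theta$ are $O(\delta^\infty)$ with all derivatives.

For $\delta\le R\le r_0$, let $Q_R$ be the flat solid torus $\{r\le R\}$ in the orbit space of $N$. On $Q_R$ we have the Hardy inequalities
\begin{equation}\label{hardy}
\int\frac{\psi^2}{\rho^2}\lesssim\int|\partial_r\psi|^2+\frac1R\int_{r=R}\psi^2,\qquad
\int\frac{\psi^2}{\lambda^2}\lesssim\int|d\psi|^2+\int\frac{\psi^2}{\rho^2}.
\end{equation}
The first follows by integrating $\psi(r)^2\le2\psi(R)^2+2\log(R/r)\int_0^R|\partial_r\psi|^2r\,dr$. The second is the three-dimensional Hardy inequality on the balls $\{\lambda<\delta/2\}$.

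\subsection{Anti-self-dual forms}

An anti-self-dual form that is invariant under the $z$-circle can be written as $\eta=u\wedge\Theta-V*u$, for a $1$-form $u$ on the flat base. Then $d\eta=du\wedge\Theta-V^{-1}d(V^2*u)$, and
\begin{equation}\label{norms}
\|\eta\|^2=4\pi\delta\int V|u|^2,\qquad
\frac{\|d\eta\|^2}{2\pi\delta}=\int|du|^2+V^{-4}|\dv(V^2u)|^2=:\mathcal D^2 .
\end{equation}
Let $p_1,\dots,p_e$ be the poles, and let $\mathbf c\in\IR^e$ have sum zero. Let $f$ be the decaying harmonic function with singularity $c_j\delta/(2\lambda)$ at $p_j$, namely
\[
f=\sum_{\xi\in\frac{2\pi}{e\delta}\IZ}\hat c_\xi\,K_0(|\xi|r)\,\ee^{i\xi x},\qquad\hat c_\xi=\frac1e\sum_jc_j\ee^{-i\xi j\delta}.
\]
The choice $u=d(f/V)$ gives a closed form $\eta_{\mathbf c}$, as in~\cite{Rub86}. It is $O(\delta^\infty)|\mathbf c|$ for $r\ge r_1$. We also need the function
\[
U=\tfrac14r^2(\Vb+1)-\sum_{m\ge1}\xi_m^{-1}\,rK_1(\xi_mr)\cos\xi_mx .
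\]
It solves $\Delta U=V$ on the base, and it has mean zero along the axis. Moreover $U(p_j)=-\sum\xi_m^{-2}=-\delta^2/24$, and $U\ge r^2/4-\delta^2/24$.

\begin{lemma}\label{l:positive}
We have $\int U|\eta_{\mathbf c}|^2\ge(\frac1{12}-o(1))\,\delta^2\|\eta_{\mathbf c}\|^2$.
\end{lemma}

\begin{proof}
Since $f$ and $V$ are harmonic, $\Delta(f^2/V)=2V|d(f/V)|^2$ away from the poles. At $p_j$ the function $f^2/V$ has singularity $c_j^2\delta/(2\lambda)$. Pairing with $1$ and with $U$ we get, up to errors $O(\delta^\infty)|\mathbf c|^2$,
\[
2\int V|d(f/V)|^2=2\pi\delta|\mathbf c|^2,\qquad
2\int UV|d(f/V)|^2=\int f^2-\frac{\pi\delta^3}{12}|\mathbf c|^2 .
\]
The coefficient $\hat c_\xi$ depends only on $\xi$ modulo $2\pi/\delta$, and the sum of $|\hat c_\xi|^2$ over the $e$ classes is $|\mathbf c|^2/e$. We have $\int_{\IR^2}K_0(|\xi|r)^2=\pi/\xi^2$. On each non-zero class, $\sum\xi^{-2}=\delta^2/(4\sin^2(\xi\delta/2))\ge\delta^2/4$. Hence $\int f^2\ge\pi\delta^3|\mathbf c|^2/4$, and the lemma follows.
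\end{proof}

\begin{lemma}\label{l:OV}
The following estimates hold on $(N,\go)$.
\begin{enumerate}
\item If $h$ is a $G$-invariant section of $\Lambda^+\otimes\Lambda^-$ supported in $\{r<r_0\}$, then $\|h/\rho\|\lesssim\|d^\nabla h\|$.
\item Let $R=\delta^{9/10}$. If $\eta$ is any anti-self-dual form supported in $\{r<R\}$, then $\inf_{\mathbf c}\|\eta-\eta_{\mathbf c}\|\lesssim R\|d\eta\|+\delta\|\eta\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Points have zero capacity, so we may assume that $h$ and $\eta$ vanish near the poles. Let $u$ be a smooth $1$-form supported in the interior of $Q_R$. Solving a Dirichlet problem, write $u=d\phi+v$, with $\dv v=0$ and with $\phi=0$ on the boundary. The tangential part of $v$ vanishes on the boundary, so Reilly's formula gives $\|du\|^2=\|\nabla v\|^2+R^{-1}\int_{r=R}|v|^2$. By~\eqref{hardy},
\begin{equation}\label{v}
\|Vv/\rho\|\lesssim\|v/\lambda\|\lesssim\mathcal D .
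\end{equation}

(1) Take $R=r_0$. By invariance we may work on the quotient of $\widetilde N$ by the translation with $x_0=\delta$ and $y_0=0$. Write $h=\sum\omega_i\otimes\eta_i$, and let $u=d\phi+v$ correspond to one of the $\eta_i$. It suffices to show that $\|Vu/\rho\|\lesssim\mathcal D$.

The form $\omega_1$ is invariant under rotations and odd under $\iota$. So for $i=1$ the function $\phi$ is independent of $y$, and is odd and $\delta$-periodic in $x$. For $i=2,3$ it has the form $A(r,x)\cos y+A'(r,x)\sin y$. In all cases $\phi$ vanishes at the poles. The function $\psi=V\phi/\rho$ has the same symmetries as $\phi$. So on each torus $\{r=\mathrm{const}\}$ its tangential Dirichlet energy is at least $\rho^{-2}\int\psi^2$.

Since $V$ is harmonic and $\phi$ vanishes at the poles and on the boundary, an integration by parts gives $\|V\,d(\phi/\rho)\|=\|d\psi\|$. Therefore
\[
I:=\int V^2\langle d\phi,d(\phi/\rho^2)\rangle=\int|d\psi|^2-\frac{r^2}{\rho^4}\psi^2\ \ge\ \int|\partial_r\psi|^2 .
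\]
Put $J=\|d\psi\|+\|\psi/\lambda\|$. By~\eqref{hardy}, we get first $\|\psi/\rho\|^2\lesssim I$, and then $J^2\lesssim I$. On the other hand, by~\eqref{v},
\[
I=-\int\frac\phi{\rho^2}\dv(V^2u)-\int V^2\langle v,d(\phi/\rho^2)\rangle\lesssim\mathcal DJ .
\]
Thus $\|V\,d\phi/\rho\|\lesssim J\lesssim\mathcal D$, and (1) follows.

(2) Decompose $\eta$ into Fourier modes along the $z$-circle. If $\eta$ has weight $j\ne0$, Cartan's formula shows that $\eta-\frac\delta{ij}\,\partial_z\lrcorner\,d\eta$ has a compactly supported primitive. Its self-dual and anti-self-dual parts then have equal norms. As $|\partial_z|\le1$, this gives $\|\eta\|\le2\delta\|d\eta\|$. So we may assume that $\eta$ is invariant under the circle, and corresponds to $u=d\phi+v$.

Choose $\mathbf c$ so that $\phi(p_j)-c_j$ does not depend on $j$. Subtract $d(\chi f/V)$ from $u$, where $\chi$ is a cutoff at $r\asymp R$. This changes $d\eta$ by $O(\delta^\infty)\|\eta_{\mathbf c}\|$. After adding a constant to $\phi$, we may thus assume that $\phi$ is Lipschitz and vanishes at the poles. It remains to show that $\|Vu\|\lesssim R\mathcal D$.

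On the balls $\{\lambda<\delta/2\}$, the one-dimensional Hardy inequality gives $\int\phi^2\lambda^{-4}\le4\int|d\phi|^2\lambda^{-2}$. Hence $\int V^4\phi^2\lesssim\delta^2\int V^2|d\phi|^2$ on these balls. By the Poincar\'e inequality the same holds on $Q_\delta$. Integrating outwards along radial lines, we get $\|V^2\phi\|\lesssim R\|V\,d\phi\|$ on $Q_R$. Finally,
\[
\|Vu\|^2=\int V^2\langle u,v\rangle-\int\phi\dv(V^2u)\lesssim\|Vu\|\,\|Vv\|+R\mathcal D\,(\|Vu\|+\|Vv\|),
\]
and $\|Vv\|\lesssim R\mathcal D$ by~\eqref{v}.
\end{proof}

\section{Einstein Dehn fillings}\label{s:gluing}

It suffices to prove Theorem~\ref{main} along an arbitrary sequence of fillings with $\ell\to\infty$. The parameters $\delta$ of the various cusps are comparable. In global estimates, $\delta$ denotes the smallest of them. We regard $\{t\ge1\}$ as including the complement of the filled cusps.

\subsection{The approximate solution}

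Define a metric $g_0$ on $M=M_\sigma$ as follows. It equals $\go$ for $r\le r_1$, it equals $\gm$ for $r\ge2r_1$ and $t\le T_*-1$, and it equals $g_X$ outside the filled cusps. In between, we interpolate with cutoff functions of $r/r_1$ and of $t-T_*$. Thus $g_0$ is $G$-invariant on the filled cusps. Extend $\rho$ to $M$ as a function of $t$, equal to $1$ on $\{t\ge1\}$. From the explicit formulas,
\begin{equation}\label{geometry}
|\nabla^j\Rm|\lesssim\rho^{-2-j}\ \text{ on }M,\qquad|\nabla^j(g_0-\go)|\lesssim\rho^{2-j}\ \text{ on }N .
\end{equation}
The error $E(g_0)$ is supported in two regions. On $\{r\le2r_1\}$, which has volume $\Ot(\delta^4)$, we have $|\nabla^jE(g_0)|\lesssim\delta^{-j}$. On $\{T_*-1\le t\le T_*\}$ it is $O(\delta^2)$ with all derivatives. Applying~\eqref{hardy} to the $L^2$-mean of a function over the $z$-circles, we also get
\begin{equation}\label{hardyM}
\|\psi/\rho\|\lesssim\|d\psi\|+\|\psi\|\qquad\text{on }M .
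\end{equation}

Write $L=L_{g_0}$. Let $\mathcal H$ be the space of symmetric $2$-tensors of class $H^1$ that are $G$-invariant on $\{t<1\}$.

\begin{lemma}\label{l:coercive}
There is a constant $c_0>0$, independent of $\delta$, such that for all $h\in\mathcal H$
\[
\langle Lh,h\rangle\ge c_0\int_{t\ge1}|h|^2,\qquad\|\nabla h\|^2+\|h/\rho\|^2\lesssim\langle Lh,h\rangle .
\]
\end{lemma}

\begin{proof}
For multiples of $g_0$ this follows from~\eqref{hardyM}, so let $h$ be trace-free. Put $\mathcal N=\|\nabla h\|+\|h/\rho\|$ and $\mathcal E^2=\|d^\nabla h\|^2+\|\rho h\|^2$. By Proposition~\ref{p:model}, $-R_+\ge c\rho^2$ outside $\{r\le2r_1\}$, for a constant $c>0$. Inside this set, $|R_+|\lesssim1$ by~\eqref{geometry}. So~\eqref{weitz} gives, for a smaller $c$,
\[
\langle Lh,h\rangle\ge c\,\mathcal E^2-\Ot(\delta^2)\,\mathcal N^2 .
\]
It remains to prove that $\mathcal N\lesssim\mathcal E$. Let $R=\delta^\epsilon$, with $\epsilon>0$ small. Cut off $h$ at $r\asymp R$, and identify the tensor bundles of $g_0$ and $\go$ by the self-adjoint isometry between the two metrics. Lemma~\ref{l:OV}(1), together with~\eqref{geometry} and~\eqref{weitz2}, gives $\mathcal N\lesssim R^{-2}\mathcal E+R^2\mathcal N$. We absorb the last term. Since $\epsilon$ is arbitrary, $\mathcal N\lesssim\mathcal E$.
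\end{proof}

Fix $0<\kappa\le1/4$ with $256\kappa^2\le c_0$. Let $w$ be a smooth weight with $|d\log w|\le4\kappa$, equal to $1$ for $t\le1$ and constant outside the filled cusps. On the filled cusps we take it to be a function of $t$ comparable to $\ee^{-4\kappa t}$. For a tensor $h$, the notation $[h]_j\lesssim A$ will mean that
\[
\delta^{-1}\|w\rho^{i+j-1}\nabla^ih\|\lesssim A\qquad\text{for every }i\ge0 .
\]
For $0<\varsigma\le1$, the explicit formulas show that a ball of radius $\varsigma\rho$ has volume $\gtrsim\varsigma^4\delta^2\rho^2w^{-2}$. On balls smaller than the curvature scale, the Sobolev and mean value inequalities hold uniformly for the normalized volume. Hence
\begin{equation}\label{sup}
[h]_j\lesssim A\quad\Longrightarrow\quad\rho^{i+j}|\nabla^ih|\lesssim A\ \text{ for every }i .
\end{equation}
By~\eqref{geometry}, the usual interior elliptic estimates hold in these norms. The description of the error gives $[E(g_0)]_2\lesssim\delta^2+\delta^{1+2\kappa}$.

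\subsection{Improving the approximation}

The operator $L$ has small eigenvalues, which come from moving the poles. Lemma~\ref{l:coercive} shows that $G$-invariance excludes them. Although $X$ has no such symmetry, we can keep it deep in the cusps to any finite order.

\begin{proposition}\label{p:improve}
For each integer $m\ge0$ there is a metric $g_m$ that is $G$-invariant for $t\le T_m:=\frac14|\log\delta|-m$, and satisfies
\[
[g_m-g_0]_0\lesssim\delta^{1+\kappa},\qquad[E(g_m)]_2\lesssim\delta^{1+(m+1)\kappa}.
\]
\end{proposition}

\begin{proof}
We argue by induction on $m$, and write $A=\delta^{1+(m+1)\kappa}$ and $DE=DE_{g_0}$. If $[h]_0\lesssim A$, then~\eqref{sup} gives
\begin{equation}\label{quadratic}
[E(g_m+h)-E(g_m)-DE(h)]_2\lesssim\delta^{1+\kappa}A .
\end{equation}
So we need a tensor $h$, $G$-invariant for $t\le T_{m+1}$, with
\begin{equation}\label{goal}
[h]_0\lesssim A,\qquad[E(g_m)+DE(h)]_2\lesssim\delta^\kappa A .
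\end{equation}
Let $\Sigma$ be the slab $\{T_{m+1}\le t\le T_m\}$. Note that $w\asymp\delta^\kappa$ on $\Sigma$.

\emph{Step 1: the gauged linear equation.} By Lemma~\ref{l:coercive} there is an $h\in\mathcal H$ such that $Lh+2E(g_m)$ annihilates $\mathcal H$. We use the identity
\[
\langle L(\psi h),\psi h\rangle=\langle Lh,\psi^2h\rangle+\big\||d\psi|\,h\big\|^2 .
\]
With $\psi=w$, Lemma~\ref{l:coercive} gives $\|wh/\rho\|\lesssim\|w\rho E(g_m)\|\lesssim\delta A$.

On the filled cusps write $h=\Pi h+h^\perp$. Then $L\Pi h=-2\Pi E(g_m)$ there, and $Lh=-2E(g_m)$ on $\{t>1\}$. Also $h^\perp=0$ for $t<1$, and $Lh^\perp=0$ for $1<t<T_m$. Apply the identity to $h^\perp$, with $\psi$ equal to $w^2$ times a cutoff that goes from $1$ to $0$ across $\Sigma$. By the choice of $\kappa$, we obtain
\[
\|h^\perp\|_{L^2(t\le4)}\lesssim\|w^2h^\perp\|_{L^2(\Sigma)}\lesssim\delta^{1+\kappa}A .
\]
Now modify $h$ by cutting off $h^\perp$ in $\{2\le t\le3\}$, so that it vanishes for $t\le2$. By elliptic regularity the new $h$ is smooth, and $[h]_0\lesssim A$. The tensor $S_1=\frac12Lh+E(g_m)$ is supported in $\{2\le t\le3\}$, and $[S_1]_2\lesssim\delta^\kappa A$.

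\emph{Step 2: the gauge term.} Let $g'=g_m+h$ and $\mathfrak b=B_{g_0}h$. By~\eqref{bianchi} and~\eqref{quadratic},
\[
E(g')+\dv^*_{g'}\mathfrak b=S_1+S_2=:S,\qquad[S_2]_2\lesssim\delta^{1+\kappa}A .
\]
Since $\rho\ge\delta$, and $\rho=1$ on the support of $S_1$, we have $\|wS\|\lesssim\delta^{1+\kappa}A$. Applying $B_{g'}$ gives
\[
\nabla^*\nabla\mathfrak b+6\mathfrak b-E(g')\mathfrak b=2B_{g'}S .
\]
Here $|E(g')|\lesssim\delta\rho^{-2}$, so this term is absorbed by~\eqref{hardyM}. Pairing with $w^2\mathfrak b$ yields $\|w\mathfrak b\|\lesssim\|wS\|$. Elliptic estimates then give $[\mathfrak b]_1\lesssim\delta^\kappa A$. Therefore $h$ satisfies~\eqref{goal}.

\emph{Step 3: restoring the symmetry.} On $\Sigma$ the metric $g_0=\gm$ is Einstein and $\Nil$-invariant. Write $h^\perp=h_{\rm av}+h_{\rm osc}$, where $h_{\rm av}$ is obtained by averaging the components in the invariant coframe over the level sets of $t$. These level sets are a fixed nilmanifold, with metrics bounded by $O(\delta^{1/2})$ times a fixed metric. The Poincar\'e inequality gives $[h_{\rm osc}]_0\lesssim\delta^{1/4}A$ on $\Sigma$.

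Since $\Pi h^\perp=0$, the tensor $h_{\rm av}$ is odd under $\iota$. So it is a combination of $dt\,dx$, $dt\,dy$, $\theta\,dx$, and $\theta\,dy$. Let $X_1=\partial_x$, $X_2=\partial_y-x\partial_z$, and $\Xi=p(t)X_1+q(t)X_2$. Then
\[
\mathcal L_\Xi g_0=2a^2p'\,dt\,dx+2b^2q'\,dt\,dy+2c^2\theta\,(p\,dy-q\,dx).
\]
We can therefore choose $p$ and $q$ algebraically so that $h'=h_{\rm av}-\mathcal L_\Xi g_0$ involves only $dt\,dx$ and $dt\,dy$.

The tensor $h'$ is the variation of $g_0$ by a shift vector $\Xi'$ in the span of $X_1,X_2$. It changes the second fundamental form $\mathrm{II}$ of the level sets by $-\frac12\mathcal L_{\Xi'}g_0$. In an invariant orthonormal frame $(v_i)$, the Codazzi equation says that the mixed components of the Ricci tensor are $\sum_j\mathrm{II}(v_j,[v_i,v_j])$. Since $[v_1,v_2]=-2nv_3$, we find
\[
DE(h')(\partial_t,X_i)=2n^2\,h'(\partial_t,X_i)\qquad(i=1,2).
\]
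On the other hand, $E(g_m)$ is $G$-invariant on $\Sigma$. So $DE(h')=DE(h_{\rm av})$ is the odd part of the average of $E(g_m)+DE(h)$. By~\eqref{goal}, we get $[h']_0\lesssim\delta^\kappa A$.

We have shown that $h^\perp=\mathcal L_\Xi g_0+h''$ on $\Sigma$, with $[h'']_0\lesssim\delta^\kappa A$. Let $\chi(t)$ go from $0$ to $1$ across $\Sigma$. On $\{t\le T_m\}$ replace $h$ by
\[
\Pi h+\mathcal L_{\chi\Xi}g_0+\chi h'' .
\]
This replaces $E(g_m)+DE(h)$ by $\Pi\big(E(g_m)+DE(h)\big)+DE(\chi h'')$. So~\eqref{goal} still holds, and the new tensor is $G$-invariant for $t\le T_{m+1}$.
\end{proof}

\subsection{The curvature near the core, and stability}

Fix $g=g_m$, with $m$ so large that $E(g)$ and its first ten derivatives are $O(\delta^{100})$. By~\eqref{geometry} and~\eqref{sup},
\begin{equation}\label{close}
\rho^j|\nabla^j(g-g_0)|\lesssim\delta^{1+\kappa}\ \text{ on }M,\qquad\rho^j|\nabla^j(g-\go)|\lesssim\delta+\rho^2\ \text{ on }N .
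\end{equation}
From now on $R_+$ refers to $g$, and $\mu$ is its largest eigenvalue. The function $\mu$ changes sign near the core, so~\eqref{weitz} does not immediately give stability. This phenomenon is related to Biquard's obstruction $\det R_+=0$ to desingularizing Einstein orbifolds~\cite{Biq13}. We compute $\mu$ to leading order.

\begin{lemma}\label{l:mu}
On $\{r\le\delta^{1/4}/4\}$ we have
\[
\mu=-36U+\Ot(\delta^{1/4}\rho^2).
\]
On this set the other two eigenvalues are $-3+o(1)$, and the eigenline of $\mu$ makes an angle $\Ot(\delta^{1/2})$ with $\omega_1$. On all of $M$ we have $-\mu\ge c_1\rho^2-C_1\delta^2$, for constants $c_1,C_1>0$.
\end{lemma}

\begin{proof}
Let $D=\{r\le\delta^{1/4}\}$. We first prove a maximum principle. Suppose that $\psi\ge0$ satisfies $\Delta\psi\ge-\Ot(\delta^{1/2})\rho^{-2}\psi$ on $D$, and let $\psi_1=(\psi-\sup_{\partial D}\psi)_+$. Pair the inequality with $\psi_1$, and use~\eqref{hardyM} and $\|1/\rho\|_{L^2(D)}\lesssim\delta$. This gives $\delta^{-1}\|\psi_1/\rho\|\lesssim\delta^{1/2}\sup\psi$. The mean value inequality then gives $\sup\psi_1\lesssim\delta^{1/2}\sup\psi$. Hence $\sup_D\psi\le2\sup_{\partial D}\psi$.

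By~\eqref{close}, $|R_+|\lesssim\delta^{1/2}\rho^{-2}$ on $D$. By~\eqref{close} and Proposition~\ref{p:model}, on $\partial D$ we have $|R_+|=O(1)$ and $|\nabla R_+|\lesssim\delta^{1/4}$. In view of~\eqref{hamilton}, the maximum principle applies to $|R_+|+1$, and shows that $R_+$ is bounded on $D$. Now differentiate~\eqref{hamilton}. The commutator of $\Delta$ and $\nabla$ involves only the Ricci tensor and the curvature of $\Lambda^+$, and not $W^-$. So $|\Delta\nabla R_+|\le C|\nabla R_+|+\delta$. Applying the maximum principle to $|\nabla R_+|+\delta^{1/4}$, and then interior estimates, we get
\begin{equation}\label{gradient}
|\nabla R_+|\lesssim\delta^{1/4}\ \text{ on }D,\qquad|\nabla^2R_+|\lesssim\delta^{1/4}\rho^{-1}\ \text{ for }r\le\delta^{1/4}/2 .
\end{equation}

Let $S\subset\widetilde N$ be the sphere over the segment $[0,\delta]$ of the axis. It is fixed by the flow of $\partial_y-\frac\delta2\partial_z$, which lies in $G$, so it is totally geodesic for $g$. Along $S$, the operator $R_+$ commutes with the rotations of the normal plane. So the sum of the tangent and normal area forms is an eigenvector, with some eigenvalue $\mu_S$, and the other two eigenvalues are equal. Up to $O(\delta^{100})$, the function $\mu_S$ is the sum of the Gauss and normal curvatures of $S$. Since $\chi(S)+S\cdot S=0$, its mean over $S$ is $O(\delta^{100})$.

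At some point of $S$ the eigenvalues are therefore $(0,-3,-3)+O(\delta^{100})$, and the first eigenline is within $\Ot(\delta)$ of $\omega_1$. By~\eqref{gradient}, the eigenvalues on $D$ are $(0,-3,-3)+\Ot(\delta^{1/4}\rho)$. The claim about the eigenline follows from~\eqref{gradient} and~\eqref{close}. In particular $\mu$ is smooth on $D$, and $\mu=\mu_S=\Ot(\delta^{5/4})$ on $S$. The area form of $S$ is $(1+\Ot(\delta))\,dx\,dz$. So the mean of $\mu$ along the axis, with respect to $dx$, is $\Ot(\delta^{9/4})$.

By~\eqref{hamilton} and~\eqref{gradient}, $\Delta_g\mu=-36+\Ot(\delta^{1/2})$. For $r\le\delta^{1/4}/2$, replacing $g$ by $\go$ changes the left-hand side by $\Ot(\delta^{1/4})$. Hence the function $\psi=\mu+36U$ satisfies
\[
\Delta\psi=\Ot(\delta^{1/4})\,V
\]
on the flat base. This holds across the poles, because $\psi$ is bounded. The function $\psi$ is independent of $y$ and $\delta$-periodic in $x$. Its mean $\bar\psi(r)$ over $x$ solves a radial equation with $\bar\psi(0)=\Ot(\delta^{9/4})$, so $\bar\psi=\Ot(\delta^{1/4}\rho^2)$. On functions of mean zero in $x$, the Green kernel is $(V-\Vb)/(2\pi\delta)$, which decays exponentially in $r/\delta$. Convolving with it gives $\psi-\bar\psi=\Ot(\delta^{9/4})$ for $r\le\delta^{1/4}/4$. This proves the formula for $\mu$.

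On this set the last claim follows from the lower bound for $U$. Outside it, $-R_+(g_0)\ge c\rho^2$, and $R_+(g)-R_+(g_0)=\Ot(\delta^{1+\kappa}\rho^{-2})=o(\rho^2)$.
\end{proof}

\begin{proposition}\label{p:stable}
For $\delta$ small, $\langle L_gh,h\rangle\ge\delta^2\|h\|^2$ for all symmetric $2$-tensors $h$.
\end{proposition}

\begin{proof}
Suppose not. Then, along a subsequence, there are trace-free tensors $h$ with $\|h\|=1$ and, by~\eqref{weitz},
\begin{equation}\label{low}
\|d^\nabla h\|^2-\langle R_+h,h\rangle\le\delta^2 .
\end{equation}
By Lemma~\ref{l:mu}, $\|d^\nabla h\|$ and $\|\rho h\|$ are $O(\delta)$. So is the norm, over $\{r\le\delta^{1/4}/4\}$, of the component of $h$ orthogonal to the eigenline of $\mu$. By~\eqref{weitz2}, $\|\nabla h\|\lesssim\delta^{-1}$.

Let $R=\delta^{9/10}$. The norm of $h$ outside $\{r\le R/2\}$ is $O(\delta^{1/10})$. In each cusp, cut off $h$ between $r=R/2$ and $r=R$, transfer it to $\go$, and let $\eta$ be its $\omega_1$-component. By~\eqref{close},
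\[
\|d\eta\|\lesssim\delta+R^{-1}\delta^{1/10}+(\delta+R^2)\delta^{-1}\lesssim R^{-1}\delta^{1/10}.
\]
Lemma~\ref{l:OV}(2) now gives $\|h-h_0\|\lesssim\delta^{1/10}$, where $h_0$ is a sum over the cusps of tensors $\omega_1\otimes\eta_{\mathbf c}$ restricted to $\{r\le r_1\}$.

The function $C_1\delta^2-\mu$ is non-negative on $M$, and it is $\Ot(\delta^2)$ on $\{r\le r_1\}$. Therefore
\[
-\langle R_+h,h\rangle\ \ge\ \int_{r\le r_1}(C_1\delta^2-\mu)|h|^2-C_1\delta^2\ =\ 36\int U|h_0|^2+o(\delta^2).
\]
By Lemma~\ref{l:positive} the right-hand side is at least $(3-o(1))\delta^2$. This contradicts~\eqref{low}.
\end{proof}

\subsection{The proof of Theorem~\ref{main}}

By the curvature and volume bounds above and the injectivity radius estimate of~\cite{CGT82}, the rescaled metrics $\hat g=\delta^{-6}g$ have uniformly bounded geometry. Consider the map
\[
\Phi(h)=\Ric_{\hat g+h}+6\delta^6(\hat g+h)+\dv^*_{\hat g+h}B_{\hat g}h
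\]
from a ball of fixed radius in $H^6(\hat g)$ to $H^4(\hat g)$. Its second derivative is uniformly bounded, and $\|\Phi(0)\|_{H^4}=O(\delta^{100})$. Its derivative at $0$ is $\frac12\delta^6L_g$. By Proposition~\ref{p:stable} and elliptic estimates, the inverse of this operator has norm $O(\delta^{-8})$. The contraction principle gives a solution of $\Phi(h)=0$ with $\|h\|_{H^6}=O(\delta^{90})$, and $h$ is smooth by elliptic regularity.

The metric $\hat g+h$ has negative Ricci curvature. Applying $B_{\hat g+h}$ to the equation and using~\eqref{bianchi}, we conclude that $B_{\hat g}h=0$. Hence $g_\sigma=\delta^6(\hat g+h)$ satisfies $\Ric=-6g_\sigma$. It is so close to $g$ in $C^2$ that $L_{g_\sigma}\ge\delta^2/2$.

Finally, $g_\sigma-g_0\to0$ uniformly on $M$, and in $C^2$ on compact subsets of $X$. Elliptic estimates for $\Phi(h)=0$ upgrade this to smooth convergence on compact subsets; here we use the metric $g$, which has bounded geometry on such sets. By Proposition~\ref{p:model}(2), $g_0\to g_X$ smoothly on compact subsets. For fixed $j$, the region $\{t\le T_*-j\}$ has volume $O(\ee^{-4j})+o(1)$, so the volumes converge. \qed

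\section{Einstein metrics on definite $4$-manifolds}\label{s:definite}

We recall Hirzebruch's surface~\cite{Hir84}; see also~\cite[Section~4.1]{DG}. Let $\zeta=\ee^{\pi i/3}$ and $\Lambda=\IZ[\zeta]$. In the Abelian surface $(\IC/\Lambda)^2$, consider the four elliptic curves parametrized by
\[
z\mapsto(z,0),\qquad z\mapsto(0,z),\qquad z\mapsto(z,z),\qquad z\mapsto(z,\zeta z).
\]
Let $\overline X$ be the blow-up at the origin. The complement $X$ of the four proper transforms is complex-hyperbolic, with four torus-like cusps of Euler number $1$. We have $\chi(\overline X)=1$, $\tau(\overline X)=-1$, and $\pi_1(\overline X)=\Lambda\oplus\Lambda$.

\begin{proof}[Proof of Theorem~\ref{definite}]
The parametrizations identify slopes with primitive elements of $\Lambda$. Choose
\[
\sigma_1=\sigma_3=j+\zeta,\qquad\sigma_2=j+1+\zeta,\qquad\sigma_4=j+d+\zeta .
\]
Their lengths are comparable to $j$, so Theorem~\ref{main} gives an Einstein metric on $M_\sigma$ for all large $j$. By Proposition~\ref{p:topology}, $\chi(M_\sigma)=5$, $\tau(M_\sigma)=3$, and
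\[
\pi_1(M_\sigma)=(\Lambda\oplus\Lambda)\big/\big\langle(\sigma_1,0),\,(0,\sigma_2),\,(\sigma_1,\sigma_1),\,(\sigma_4,\zeta\sigma_4)\big\rangle .
\]
Since $\sigma_1$ and $\sigma_2$ generate $\Lambda$, the first three relations kill the second summand. What remains is $\Lambda/\langle\sigma_1,\sigma_4\rangle\cong\IZ/d$. Hence $b_1=0$ and $b_2=3=\tau$, so the intersection form is positive definite.

A positive definite unimodular form of rank three is diagonal. So for $d=1$, Freedman's theorem~\cite{Fre82} shows that $M_\sigma$ is homeomorphic to $\CP^2\#\CP^2\#\CP^2$.
\end{proof}

\section{Final remarks and questions}

It is instructive to see how the obstruction of~\cite{DG} disappears. For the surfaces $X_e$ of that paper, the disk bundle filling has $(\chi,\tau)=(e,-e)$. By Proposition~\ref{p:topology}, our fillings have $(\chi,\tau)=(5e,3e)$, which satisfies the Hitchin--Thorpe inequality.

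Our proof requires the slopes to have comparable lengths, because filling one cusp perturbs the shapes of the others. When $X$ has a single cusp this condition is empty, and all but finitely many slopes give Einstein manifolds. In the real-hyperbolic case, Bamler~\cite{Bam12} needs no such condition.

\begin{question}
Does $M_\sigma$ admit an Einstein metric as soon as all the slopes are sufficiently long?
\end{question}

We have not determined the diffeomorphism types of the simply connected manifolds in Theorem~\ref{definite}. Either the standard $\#3\,\CP^2$ carries a negative Einstein metric, or these manifolds are exotic copies of it.

\begin{question}
Are these manifolds diffeomorphic to $\#3\,\CP^2$? Is there an Einstein manifold homeomorphic to $\CP^2\#\CP^2$?
\end{question}

\begin{thebibliography}{CGT82}

\bibitem[And06]{And06} M.~T. Anderson, \emph{Dehn filling and Einstein metrics in higher dimensions}, J. Differential Geom. \textbf{73} (2006).

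\bibitem[And10]{And10} M.~T. Anderson, \emph{A survey of Einstein metrics on 4-manifolds}, Handbook of geometric analysis, No.~3, International Press, 2010.

\bibitem[Art26]{Art26} D.~Artacho, \emph{Stability of Einstein 4-manifolds satisfying a chiral curvature condition}, arXiv:2609.15159.

\bibitem[Bam12]{Bam12} R.~H. Bamler, \emph{Construction of Einstein metrics by generalized Dehn filling}, J. Eur. Math. Soc. \textbf{14} (2012).

\bibitem[Bes87]{Bes87} A.~L. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem[Biq13]{Biq13} O.~Biquard, \emph{D\'esingularisation de m\'etriques d'Einstein. I}, Invent. Math. \textbf{192} (2013).

\bibitem[BG22]{BG22} O.~Biquard and H.~Guenancia, \emph{Degenerating K\"ahler--Einstein cones, locally symmetric cusps, and the Tian--Yau metric}, Invent. Math. \textbf{230} (2022).

\bibitem[BO23]{BO} O.~Biquard and T.~Ozuch, \emph{Instability of conformally K\"ahler, Einstein metrics}, preprint, 2023.

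\bibitem[CGT82]{CGT82} J.~Cheeger, M.~Gromov, and M.~Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. \textbf{17} (1982).

\bibitem[DG21]{DG} L.~F. Di~Cerbo and M.~Golla, \emph{On the impossibility of four-dimensional complex-hyperbolic Einstein Dehn filling}, arXiv:2111.12667.

\bibitem[FKS21]{FKS21} J.~Fine, K.~Krasnov, and M.~Singer, \emph{Local rigidity of Einstein 4-manifolds satisfying a chiral curvature condition}, Math. Ann. \textbf{379} (2021).

\bibitem[Fre82]{Fre82} M.~H. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. \textbf{17} (1982).

\bibitem[FHJ25]{FHJ} X.~Fu, H.-J. Hein, and X.~Jiang, \emph{A continuous cusp closing process for negative K\"ahler--Einstein metrics}, Geom. Funct. Anal. \textbf{35} (2025).

\bibitem[GW00]{GW00} M.~Gross and P.~M.~H. Wilson, \emph{Large complex structure limits of K3 surfaces}, J. Differential Geom. \textbf{55} (2000).

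\bibitem[Ham86]{Ham86} R.~S. Hamilton, \emph{Four-manifolds with positive curvature operator}, J. Differential Geom. \textbf{24} (1986).

\bibitem[Hir84]{Hir84} F.~Hirzebruch, \emph{Chern numbers of algebraic surfaces: an example}, Math. Ann. \textbf{266} (1984).

\bibitem[Hit74]{Hit74} N.~Hitchin, \emph{Compact four-dimensional Einstein manifolds}, J. Differential Geom. \textbf{9} (1974).

\bibitem[LLL26]{LLL26} C.-H. Lee, C.~Li, and W.~Liu, \emph{Fillings of complete K\"ahler--Einstein metrics}, arXiv:2612.12428.

\bibitem[LS26]{LS26} M.~Li and S.~Sun, \emph{Compact toric Einstein four-manifolds}, arXiv:2610.10425.

\bibitem[OV96]{OV96} H.~Ooguri and C.~Vafa, \emph{Summing up Dirichlet instantons}, Phys. Rev. Lett. \textbf{77} (1996).

\bibitem[Ozu26]{Ozu26} T.~Ozuch, \emph{Positive Einstein metrics on infinitely many four-manifolds}, arXiv:2610.08052.

\bibitem[Rub86]{Rub86} P.~J. Ruback, \emph{The motion of Kaluza--Klein monopoles}, Comm. Math. Phys. \textbf{107} (1986).

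\end{thebibliography}

\end{document}
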